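\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\vs}{\varsigma}
\newcommand{\tO}{\widetilde O}
\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\stepcounter{paraga}\noindent{\bf\arabic{paraga}.}\ }

\begin{document}

\title[Nekhoroshev exponents for steep Hamiltonians]{The sharp order of the
Nekhoroshev exponent for H\"older steep Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

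\begin{abstract}
The known stability exponents for steep Hamiltonians in $n$ degrees of freedom
involve the product of $n-2$ steepness indices, and this was conjectured to be
optimal. We prove that $\lfloor n/3\rfloor$ factors suffice, for H\"older and
for analytic perturbations, and that in the H\"older class this number cannot be
lowered when $n\ge4$. More precisely, for $C^\ell$ perturbations of size $\eps$
and indices bounded by a large number $\al$, the optimal stability time is
$\eps^{-\mathtt a^*}$, where $\mathtt a^*$ equals
$1+\ell\al^{-\lfloor n/3\rfloor}$ up to factors depending only on $n$. We also
remove the logarithmic loss from the estimate of Barbieri, Marco and Massetti.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\paraga We study how the stability time of a near-integrable system
\begin{equation}\label{H}
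H(I,\theta)=h(I)+f(I,\theta),\qquad (I,\theta)\in B_R\times\T^n,
\end{equation}
depends on the degeneracy of $h$. Here $B_R=(-R,R)^n$, $\T=\R/2\pi\Z$, and $f$
has norm at most $\eps$. The degeneracy is measured by the steepness indices
$\al_1,\dots,\al_{n-1}$, whose definition is recalled below.

\paraga {\bf The known results.} For analytic $H$ and steep $h$, Nekhoroshev
\cite{N77} proved that the actions move by $O(\eps^b)$ during a time
$\exp(c\eps^{-a})$. If $h$ is quasi-convex one may take $a=b=1/(2n)$
\cite{LN,P}. At the cost of a smaller $b$, the exponent $a$ can then be brought
close to $1/(2(n-2))$ \cite{BM,ZZ}, which examples show to be the limit
\cite{Z}. See \cite{MS} for the Gevrey class and \cite{B} for finite regularity.

In the general steep case, Guzzo, Chierchia and Benettin \cite{GCB} obtained
\[
a=\frac1{2P},\qquad b=\frac1{2P\al_{n-1}},\qquad P:=n\al_1\cdots\al_{n-2},
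\]
and conjectured that this value of $a$ is optimal. Barbieri, Marco and Massetti
\cite{BMM} combined their geometric construction with analytic smoothing. For
$f\in C^\ell$, $\ell\ge n+1$, they proved
\begin{equation}\label{old}
|I(t)-I(0)|\le C\eps^{\frac1{2P\al_{n-1}}}\qquad\text{for}\qquad
|t|\le c\,|\ln\eps|^{1-\ell}\,\eps^{-\frac{\ell-1}{2P}-\frac12},
\end{equation}
and asked for examples showing that the exponents are sharp. Related estimates
have since been obtained near Diophantine tori \cite{BF} and under quasi-periodic
forcing \cite{BBGL}. We know of no improvement on $P$ for general steep
functions, and of no unstable example exhibiting a product of indices.

\paraga {\bf Purpose of the work.} We show that $P$ is not optimal: three
consecutive multiplicities of resonance can be handled at the price of one
factor. We then construct unstable systems in which every three degrees of
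freedom do produce a new factor.

\paraga {\bf Main results.} Let $|\cdot|$ be the Euclidean norm, $\pi_V$ the
orthogonal projection on a subspace $V$, and $\om=\nabla h$. Throughout, $h$ is
real-analytic near $\overline{B_{R+\delta}}$ for some $\delta>0$.

\begin{defn}
The function $h$ is \emph{steep} in $B_R$, with indices
$\al_1,\dots,\al_{n-1}\ge1$, if $\inf_{B_R}|\om|>0$ and there are $C_j>0$ such
that
\[
\max_{0\le t\le\xi}\ \min_{u\in\Gamma,\,|u|=t}|\pi_\Gamma\om(I+u)|>C_j\xi^{\al_j}
\]
for all $I\in B_R$, $\xi\in(0,\delta]$ and all subspaces $\Gamma\perp\om(I)$ of
dimension $j\in\{1,\dots,n-1\}$.
\end{defn}

The number which replaces $P$ is defined by a descending recursion. Put
$E_{n-1}=n$. For $1\le j\le m\le\min(j+2,n-2)$ put
\begin{equation}\label{E}
E_{j,m}=\begin{cases}\al_jE_{j+1}&\text{if }m=j,\\
\max(\al_j,\al_{m-1}+\al_m)\,\big(E_{m+1}+m(m-2)\big)+m&\text{if }m>j,
\end{cases}
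\end{equation}
and $E_j=\min_mE_{j,m}$. Always choosing $m=j$ gives $P$. One may instead cut
$\{1,\dots,n-2\}$ into $\lfloor n/3\rfloor$ blocks of length at most three and
use $E_{j,m}\le2\al(E_{m+1}+n^2)$, where $\al=\max_{j\le n-2}\al_j$. Hence
\begin{equation}\label{Ebound}
E_1\le\min\big(n\al_1\cdots\al_{n-2},\ 3n^2(2\al)^{\lfloor n/3\rfloor}\big).
\end{equation}

\begin{thm}[Stability]\label{stab}
Let $n\ge3$, let $\ell\ge n+1$ be real, and let $h$ be steep in $B_R$. Set
\[
\mathtt a=\frac{\ell-1}{2E_1}+\frac12,\qquad \mathtt b=\frac1{2E_1\al_{n-1}}.
\]
There are $\eps_0,c,C>0$ such that, if
$|f|_{C^\ell(B_R\times\T^n)}\le\eps\le\eps_0$, every solution of \eqref{H} with
$I(0)\in B_{R/4}$ satisfies
\[
|I(t)-I(0)|\le C\eps^{\mathtt b}\qquad\text{for}\qquad|t|\le c\,\eps^{-\mathtt a}.
\]
If instead $f$ is real-analytic and bounded by $\eps$ on a fixed complex
neighborhood of $\overline{B_R}\times\T^n$, the same bound holds for
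$|t|\le\eps^{-1/2}\exp(c\,\eps^{-1/(2E_1)})$.
\end{thm}

\begin{thm}[Instability]\label{instab}
For every $n\ge4$ there is $\mathtt C_n$ with the following property. For every
$\al\ge\mathtt C_n$ there are $R>0$ and a polynomial $h$, steep in $B_R$ with
indices $\al_1=\dots=\al_{n-1}=\al$, such that for every $\ell\ge1$ and every
sufficiently small $\eps$ there are $f\in C^\infty$ with $|f|_{C^\ell}\le\eps$
and a solution of \eqref{H} with $I(0)\in B_{R/4}$ and
\[
|I(T)-I(0)|\ge R/5\qquad\text{for some}\qquad
0<T\le\eps^{-\mathtt C_n(1+\ell\al^{-\lfloor n/3\rfloor})}.
\]
\end{thm}

Let $\mathtt a^*(n,\ell,\al)$ be the supremum of the exponents $a$ with this
property: for each steep $h$ with indices at most $\al$, the drift over
$|t|\le\eps^{-a}$ tends to $0$ with $\eps$, uniformly in $|f|_{C^\ell}\le\eps$
and in the initial condition in $B_{R/4}\times\T^n$. The two theorems and
\eqref{Ebound} give its order of magnitude.

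\begin{cor}
For $n\ge4$ there is $\mathtt C'_n$ such that, for all $\ell\ge n+1$ and
$\al\ge\mathtt C'_n$,
\[
\frac1{\mathtt C'_n}\Big(1+\frac{\ell}{\al^{\lfloor n/3\rfloor}}\Big)
\le\mathtt a^*(n,\ell,\al)\le
\mathtt C'_n\Big(1+\frac{\ell}{\al^{\lfloor n/3\rfloor}}\Big).
\]
\end{cor}

\begin{rmk}\

$\bullet$ Theorem \ref{stab} improves \eqref{old} in every case, since
$E_1\le P$ and there is no logarithm.

$\bullet$ For $n\ge5$, both exponents are strictly better for \emph{every} steep
$h$ which is not quasi-convex. Indeed, at some $I$ there is $v\ne0$ with
$v\perp\om(I)$ and $D^2h(I)v\cdot v=0$. Taking $\Gamma\ni v$ orthogonal to
$\om(I)$ and to $D^2h(I)v$ shows that $\al_j\ge2$ for $j\le n-2$. As $E_4\ge5$,
\[
E_1\le\tfrac12\al_1\al_2\al_3(E_4+3)+3<\al_1\al_2\al_3E_4\le P.
\]
So the analytic statement disproves the conjecture of \cite{GCB}.

$\bullet$ For $n=4$ one has $E_1=\min(4\al_1\al_2,\,4\al_1+4\al_2+2)$. For
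$n=3$, and in the quasi-convex case, only the logarithm is gained.
\end{rmk}

\paraga {\bf Prospects.} Our sharpness statement concerns the time exponent as a
function of $\ell$ and of a common bound for the indices. It holds up to a
constant depending on $n$, which is very large in our proof. We do not determine
the exact exponent for a given list of indices, nor the optimal radius. The
unstable perturbations are smooth, and analytic examples remain to be found.

\smallskip
Section \ref{s2} describes the two mechanisms. Section \ref{s3} contains the
analytic input. Theorems \ref{stab} and \ref{instab} are proved in Sections
\ref{s4} and \ref{s5}. The results we quote are stated in the Appendix.

\section{General setting: a geometric framework}\label{s2}

The first two paragraphs are a guide and are not used in the proofs.

\paraga {\bf Descending three multiplicities at once.} Near a resonance of
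multiplicity $m$, the actions stay close to an $m$-dimensional plane. In
Nekhoroshev's trapping argument, steepness forces an orbit which travels a
distance $r$ in this plane to detune from the resonance by $r^{\al_m}$. Repeating
this for each $m$ produces $P$.

We also use the conservation of energy. On the energy level inside the plane, the
resonances of multiplicity $m-1$ form small islands, and we can bound their
number. An orbit which always stays in resonances of multiplicity at least $m-2$
can only make short excursions from these islands. So it cannot travel far, in
whatever order it visits them.

\paraga {\bf Amplifying a frequency range.} Suppose that an action $y$ can be
steered freely in $[-r,r]$, and that $h$ contains the terms
$yz+\tilde y^\beta(u-\varphi(\tilde y))$. On the curve $u=\varphi(\tilde y)$ the
frequencies of $\tilde y$ and $u$ are $O(\tilde y^\beta)$. They can be put in
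resonance with the frequency $y$ of $z$ as long as $|\tilde y|\ll r^{1/\beta}$.
Thus the three new actions $z,\tilde y,u$ turn the range $r$ into $r^{1/\beta}$.
Our examples iterate this construction while keeping all indices $O(\beta)$.

\paraga {\bf Conventions.} We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$ with
$C$ depending only on the fixed data ($n,\ell,R,h$ and the analyticity widths).
We write $A\asymp B$ if $A\lesssim B\lesssim A$. We set
$\Z^n_K=\{k\in\Z^n:|k|\le K\}$, and call \emph{$K$-subspace} a subspace of $\R^n$
spanned by elements of $\Z^n_K$. Finally, $M\ge1$ is a Lipschitz constant for
$\om$.

\section{Analytic smoothing without logarithmic loss}\label{s3}

Let $K$ be large, with $K\sqrt\eps\le1$, and put $T_K=\eps^{-1/2}K^{\ell-1}$. In
the analytic case put $T_K=\eps^{-1/2}e^{K\sigma/6}$, where $\sigma>0$ is fixed
and smaller than the analyticity width. An \emph{arc} is a piece of orbit of
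duration at most $T_K$ whose actions stay in $\overline{B_{R/3}}$. Its diameter
is that of its projection to the action space.

\begin{lemma}\label{conf}
There is a constant $C_0\ge1$ with the following property. Let $V$ be a
$K$-subspace. If $|k\cdot\om(I(t))|\ge C_0K\sqrt\eps$ along an arc for all
$k\in\Z^n_K\setminus V$, then $|\pi_{V^\perp}(I(t)-I(t'))|\le C_0\sqrt\eps$ along
that arc.
\end{lemma}

\begin{proof}
We follow the strategy of \cite{BMM}, with a wider strip in the angles. Let
$\mathtt f$ be given by Lemma \ref{smooth} with $K'=K/(12\ell)$, and put
$\sigma=\ln(1+K')/(2K')$. By concavity of the logarithm,
\[
e^{\sigma|k|_1}\le(1+|k|_1)^{1/2}\qquad\text{for }|k|_1\le K'.
\]
Since $\sum_k(1+|k|)^{-n-1/2}<\infty$, we get
$\|\mathtt f\|_{\varrho,\sigma}\lesssim\eps$ for $\varrho=\sqrt\eps$. Moreover
$e^{-K\sigma/6}=(1+K')^{-\ell}$.

For large $C_0$, Lemma \ref{nf} applies to the set $D$ of actions of the arc,
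with $\Lambda=V\cap\Z^n$ and $\gamma=C_0K\sqrt\eps$. It gives
\[
H\circ\Psi=h+g+f^*+(f-\mathtt f)\circ\Psi .
\]
In the variables $(I/\varrho,\theta/\sigma)$, Cauchy's estimates show that $\Psi$
is $O(1/C_0)$-close to the identity in $C^1$ on the real part of
$D_{\varrho/4}\times\T^n$. Hence the arc is the image of an orbit of
$H\circ\Psi$ in this domain, and $|\partial_\theta\Psi|\lesssim1$ there. Since
$\pi_{V^\perp}\partial_\theta g=0$, the $V^\perp$-component of the new actions
has speed
\[
\lesssim\sigma^{-1}K^{-\ell}\eps+K^{1-\ell}\eps\lesssim K^{1-\ell}\eps .
\]
Integrating and returning to the old actions gives a bound $O(\sqrt\eps)$, with a
constant independent of $C_0$. In the analytic case take $\mathtt f=f$ and the
fixed $\sigma$.
\end{proof}

\section{Estimates of stability}\label{s4}

\subsection{The resonant patchwork}
As in \cite{P,GCB}, we weight resonances by their covolume. For a $K$-subspace
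$V$, let $|V|\ge1$ be the covolume of $V\cap\Z^n$ in $V$, with $|\{0\}|=1$. Put
\[
w_V=\frac{K^{\dim V}}{|V|},\qquad d_V(I)=\frac{|\pi_V\om(I)|}{w_V},\qquad
d_j(I)=\min_{\dim V=j}d_V(I),
\]
the minimum being over $K$-subspaces. Thus $d_0=0$ and $d_n=K^{-n}|\om|$.

\begin{lemma}\label{latt}
Let $V,W$ be $K$-subspaces.
\begin{enumerate}
\item If $W\subset V$, then $1\le w_W\le w_V\le K^{\dim V}$.
\item If $k\in\Z^n_K\setminus V$, then $d_{V+\R k}\le2d_V+|k\cdot\om|/(Kw_V)$.
\item If $\max(\dim V,\dim W)\le l\le\dim(V+W)$, then $d_l\le3^n\max(d_V,d_W)$.
\item $\#(V\cap\Z^n_K)\lesssim w_V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V'=V+\R k$ and $k'=\pi_{V^\perp}k$. Then $|V'|\le|V||k'|$, so
$w_{V'}\ge w_VK/|k'|\ge w_V$. This gives (1). It also gives (2), because
\[
|\pi_{V'}\om|\le|\pi_V\om|+\big(|k\cdot\om|+K|\pi_V\om|\big)/|k'|.
\]
For (3), assume $w_W\le w_V$ and adjoin to $V$, one at a time, vectors
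$k\in W\cap\Z^n_K$. As $|k\cdot\om|\le Kw_Wd_W$, each step replaces the current
value $d$ by at most $2d+d_W$. For (4), the Voronoi cells of $V\cap\Z^n$ have
volume $|V|$ and diameter at most $nK$. Those centered in $\Z^n_K$ therefore lie
in a ball of radius $(n+1)K$.
\end{proof}

\begin{lemma}\label{isol}
There is $c_1\in(0,1)$ with the following property. If $d_{m+1}(I_0)\ge\la>0$,
there is a $K$-subspace $V$ with $\dim V\le m$ such that, for $I\in B_R$ with
$|I-I_0|\le c_1w_V\la$:
\begin{enumerate}
\item $|k\cdot\om(I)|\ge c_1Kw_V\la$ for all $k\in\Z^n_K\setminus V$;
\item every $K$-subspace $W$ with $\dim W\le m$ and $d_W(I)\le c_1\la$ lies in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\la_l=3^{n(l-m-1)}\la$. Let $i\le m$ be the largest index with
$d_i(I_0)<\la_i$, and let $V$ realize $d_i(I_0)$. Since
$d_{i+1}(I_0)\ge3^n\la_i$, Lemma \ref{latt}(2) gives
$|k\cdot\om(I_0)|\ge Kw_V\la_i$ for $k\in\Z^n_K\setminus V$. Thus
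$|k\cdot\om(I)|\ge Kw_V\la_i/2$ if $|I-I_0|\le w_V\la_i/(2M)$, which gives (1).

For such $I$, suppose that $W\not\subset V$, $\dim W\le m$ and $d_W(I)<\la_i/2$.
Applying the last bound to some $k\in(W\cap\Z^n_K)\setminus V$ shows that
$w_W\ge w_V$. Hence $d_W(I_0)<\la_i$. This contradicts the choice of $i$,
directly if $\dim W>i$, and through Lemma \ref{latt}(3) with $l=i+1$ otherwise.
\end{proof}

\subsection{The resonant blocks}
The next lemma is the usual consequence of steepness; compare
\cite[Lemma 2.1]{GCB}.

\begin{lemma}\label{steep}
Let $V$ be any subspace of dimension $j\in\{1,\dots,n-1\}$, and let
$\mathcal C\subset B_{R/2}$ be connected. If $|\pi_{V^\perp}(I-I')|\le\sigma$ and
$|\pi_V\om(I)|\le\sigma$ for all $I,I'\in\mathcal C$, then
$\operatorname{diam}\mathcal C\lesssim\sigma^{1/\al_j}$.
\end{lemma}

\begin{proof}
We may assume that $\sigma$ is small. Fix $I_0\in\mathcal C$ and let $\Gamma$ be
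the projection of $V$ on $\om(I_0)^\perp$. Then $\dim\Gamma=j$ and
$\|\pi_\Gamma-\pi_V\|\lesssim\sigma$. For $I\in\mathcal C$, the vector
$u=\pi_\Gamma(I-I_0)$ satisfies $|I_0+u-I|\lesssim\sigma$, whence
$|\pi_\Gamma\om(I_0+u)|\lesssim\sigma$. The values of $|u|$ fill an interval
containing $0$. By steepness, its length is $\lesssim\sigma^{1/\al_j}$.
\end{proof}

On an energy level, one resonance relation can be dispensed with.

\begin{lemma}[Islands]\label{island}
Let $W\subset V$ be any subspaces of dimensions $m-1$ and $m$, where
$2\le m\le n-1$. Let $I_0\in B_{R/2}$ and $0<\sigma\le1$. Then
\[
S=\{I\in B_{R/2}\cap(I_0+V):\ |\pi_W\om(I)|\le\sigma,\ |h(I)-h(I_0)|\le\sigma\}
\]
is a union of $O(1)$ sets of diameter $\lesssim\sigma^{1/(\al_{m-1}+\al_m)}$.
\end{lemma}

\begin{proof}
Let $e$ be a unit vector of $V$ orthogonal to $W$, and put
$\tau=\sigma^{\al_m/(\al_{m-1}+\al_m)}$. Split $S$ according to whether
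$|e\cdot\om|\le\tau$ or not. Apply Lemma \ref{omin} to both parts, with
$V,W,e,I_0,\sigma,\tau$ as independent parameters.

On a piece of the first part $|\pi_V\om|\le2\tau$. By Lemma \ref{steep}, its
diameter is $\lesssim\tau^{1/\al_m}$.

In a piece of the second part, along the paths of Lemma \ref{omin} we have
\[
\tau\,|d(e\cdot I)|\le|dh|+\sigma|dI|.
\]
These paths have length $O(1)$, and $h$ has total variation $O(\sigma)$ on them.
So $e\cdot I$ varies by $O(\sigma/\tau)$ on the piece. Lemma \ref{steep}, applied
to $W$, bounds its diameter by $O((\sigma/\tau)^{1/\al_{m-1}})$. By the choice of
$\tau$, both bounds are the required one.
\end{proof}

\begin{lemma}[Excursions]\label{exc}
Let $1\le j\le n-1$ and $\la\ge C_0\sqrt\eps$. Suppose that $d_j<\la$ and
$d_{j+1}\ge3^n\la$ along an arc. Then a single $K$-subspace $U$ of dimension $j$
satisfies $d_U<\la$ along the whole arc, and the arc has diameter
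$\lesssim(w_U\la)^{1/\al_j}$.
\end{lemma}

\begin{proof}
By Lemma \ref{latt}(3), at each time exactly one $U$ of dimension $j$ satisfies
$d_U<\la$. This is an open condition, so $U$ is constant. By Lemma \ref{latt}(2),
$|k\cdot\om|\ge K\la$ for $k\in\Z^n_K\setminus U$. Now apply Lemma \ref{conf},
and then Lemma \ref{steep} with $\sigma=w_U\la$.
\end{proof}

\subsection{Proof of Theorem \ref{stab}}
Note that $E_{j,m}\ge E_{m+1}\ge n$.

\begin{prop}[Descent]\label{desc}
Let $1\le j\le m\le\min(j+2,n-2)$. For each $c\in(0,1]$ there is $c'\in(0,c]$,
independent of $K$ and $\eps$, with the following property. Put
$\la=cK^{-E_{m+1}}$ and $\la'=c'K^{-E_{j,m}}$, and assume that
$\la'\ge C_0\sqrt\eps$. If an arc starts at $I_0$ with $d_{m+1}(I_0)\ge\la$, and
$d_j<\la'$ along it, then it stays within $K^{-2}$ of $I_0$.
\end{prop}

\begin{proof}
Take $V$ from Lemma \ref{isol}, and put $w=w_V\le K^m$ and $r=c_1w\la\le K^{-2}$.
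Suppose that the arc reaches distance $r$ from $I_0$, and stop it at the first
such time. Choose $c'$ so small that $3^n\la'\le c_1\la$, and put $\sigma=w\la'$.
By Lemmas \ref{isol} and \ref{conf}, two facts hold along the arc:
\begin{itemize}
\item[(a)] $|\pi_{V^\perp}(I(t)-I(t'))|\le\la'$;
\item[(b)] if $\dim W\le m$ and $d_W(I(t))\le3^n\la'$, then $W\subset V$, and
hence $|\pi_W\om(I(t))|\le3^n\sigma$.
\end{itemize}

\emph{The case $m=j$.} By (b), the subspace realizing $d_j$ is always $V$. Lemma
\ref{steep} gives $(w\la)^{\al_j}\lesssim w\la'$, so $\la^{\al_j}\lesssim\la'$.
This is false for small $c'$.

\emph{The case $m>j$.} Put $A=\max(\al_j,\al_{m-1}+\al_m)$. Let $\mathcal T$ be
the closed set of times at which $d_{m-1}\le3^n\la'$. Fix any $m$-dimensional
subspace $\widetilde V\supset V$. Conservation of energy gives
$|h(I(t))-h(I_0)|\le2\eps$. So, by (a) and (b), for $t\in\mathcal T$ the
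projection of $I(t)$ on $I_0+\widetilde V$ belongs to a set $S$ of Lemma
\ref{island}, with $O(\sigma)$ in place of $\sigma$, for some $K$-subspace
$W\subset V$ of dimension $m-1$. By Lemma \ref{latt}(4) there are $O(w^{m-1})$
such $W$. Hence $I(\mathcal T)$ is covered by $O(w^{m-1})$ balls of radius
$O(\sigma^{1/A})$.

If $j=m-1$, every time belongs to $\mathcal T$. If $j=m-2$, Lemma \ref{exc}
applies to each component of the complement of $\mathcal T$, and $U\subset V$ by
(b). The corresponding subarc has diameter
$\lesssim\sigma^{1/\al_j}\le\sigma^{1/A}$. It is either the whole arc or has an
endpoint in $I(\mathcal T)$.

In all cases the whole arc is covered by $O(w^{m-1})$ balls of radius
$O(\sigma^{1/A})$. Since it is connected, $w\la\lesssim w^{m-1}(w\la')^{1/A}$.
Therefore
\[
\la'\gtrsim w^{-1}(\la w^{2-m})^A\ge c^AK^{-m-A(E_{m+1}+m(m-2))}=c^AK^{-E_{j,m}},
\]
which is again false for small $c'$.
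\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Choose $n-1=j_0>j_1>\dots>j_p=1$ realizing the minima in the recursion, so that
$E_{j_{i+1}}=E_{j_{i+1},\,j_i-1}$. Put $\kappa_0=\min(1,3^{-n}\inf|\om|)$, and let
$\kappa_{i+1}$ be the constant $c'$ of Proposition \ref{desc} for $c=\kappa_i$.
Set
\[
K=c_0\,\eps^{-1/(2E_1)},\qquad\la_i=\kappa_iK^{-E_{j_i}}.
\]
The $\la_i$ are nonincreasing and $\la_p=\kappa_pc_0^{-E_1}\sqrt\eps$. We fix
$c_0$ so small that $\la_p\ge4MC_0\sqrt\eps$.

Consider an arc starting in $B_{R/4}$. Until the first time at which
$d_{n-1}\ge\la_0$, Lemma \ref{exc} bounds its displacement by
$O((K^{n-1}\la_0)^{1/\al_{n-1}})=O(K^{-1/\al_{n-1}})$. From a time at which
$d_{j_i}\ge\la_i$ until the first subsequent time at which
$d_{j_{i+1}}\ge\la_{i+1}$, the displacement is at most $K^{-2}$, by Proposition
\ref{desc}. If one of these times is never reached, the corresponding bound holds
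to the end of the arc.

Finally, suppose that $d_1\ge\la_p$ at some point of the arc. By Lemma
\ref{latt}(2), $|k\cdot\om|\ge K\la_p/2$ for all $k\in\Z^n_K\setminus\{0\}$ on
the ball of radius $\la_p/(2M)\ge2C_0\sqrt\eps$ about that point. By Lemma
\ref{conf} with $V=\{0\}$, the arc never leaves this ball.

The total displacement is thus $O(K^{-1/\al_{n-1}})=O(\eps^{\mathtt b})$. In
particular the orbit cannot reach $\partial B_{R/3}$ before time $T_K$. Negative
times are treated in the same way.
\end{proof}

\section{Estimates of instability}\label{s5}

Let $n\ge4$, $s=\lfloor n/3\rfloor$ and $N=n^2+n+1$, and let $\beta\ge6$ be an
even integer. Implied multiplicative constants may now depend on $\beta$.
\emph{Unspecified exponents depend only on $n$.}

\subsection{The integrable Hamiltonian}
For $s\ge2$ we name the actions
\[
y_1,\dots,y_s,\quad z_1,\dots,z_{s-1},\quad u_2,\dots,u_s,\quad x,\ v,\quad
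\zeta\in\R^{n-3s},
\]
and write $I=(y_1,z_1,X)$ with $X\in\R^{n-2}$. Let $P_j(y)$, $Q_j(y)$ and $Q(I)$
be polynomials of degree at most $2N$ whose coefficients are independent and
uniformly distributed in $[-1,1]$. Put $g_j=y^\beta P_j$, $\varphi_j=yQ_j$, and
\begin{align*}
h_1(X)&=\sum_{j=2}^{s-1}y_jz_j+\sum_{j=2}^sg_j(y_j)\big(u_j-\varphi_j(y_j)\big)
+v-x(x+y_s),\\
\Delta(I)&=|z|^2+|\zeta|^2+\sum_{j=2}^s\big(u_j-\varphi_j(y_j)\big)^2
+\big(v-x(x+y_s)\big)^2,\\
h(I)&=y_1^{\beta+1}+y_1z_1+h_1(X)+\Delta(I)Q(I).
\end{align*}
For $s=1$ the actions are $y_1,z_1,x,v$ and $\zeta\in\R^{n-4}$, the sums over $j$
are empty, and $x(x+y_s)$ is replaced by $x^2$.

The set $\Sigma=\{\Delta=0\}$ is a graph over $(x,y_1,\dots,y_s)$ and has the
form $\R\times\{0\}\times\Sigma_1$. Since $\om(0)\ne0$, we can fix $R\le1/4$ with
$\om\ne0$ on $\overline{B_{2R}}$.

\begin{prop}\label{gen}
There is $\gamma_n$, depending only on $n$, such that $h$ is almost surely steep
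in $B_R$ with all indices equal to $\gamma_n\beta$.
\end{prop}

The proof is a parameter count, in the spirit of the genericity and prevalence
theorems of \cite{N73,Ni07}. The point is that the bound is linear in $\beta$.
For $I,I'\in\Sigma$ we have
\begin{equation}\label{bil}
\om(I)\cdot(I'-I)=(x'-x)(x'-x+y_s'-y_s)+\sum_{j=1}^s\mathcal B_j(y_j,y_j'),
\end{equation}
where the first term is $(x'-x)^2$ if $s=1$, and
\begin{align*}
\mathcal B_1(y,y')&=(\beta+1)y^\beta(y'-y),\\
\mathcal B_j(y,y')&=g_j(y)\big[\varphi_j(y')-\varphi_j(y)-\varphi_j'(y)(y'-y)\big]
\qquad(j\ge2).
\end{align*}
Write $Y=y^{\beta+1}$. As $\beta$ is even,
$|Y'-Y|\asymp(|y|+|y'|)^\beta|y'-y|$. So on $[-1,1]$
\begin{equation}\label{Y}
|\mathcal B_j(y,y')|\lesssim|Y'-Y|,\qquad
|y'-y|^{\beta+1}\lesssim|Y'-Y|\lesssim|y'-y|.
\end{equation}

\begin{lemma}\label{BC}
There is an integer $D=D(n)\ge1$ such that, almost surely, for all sufficiently
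small $\rho\in\{2^{-i}\}_{i\ge1}$ neither of the following exists. Here
$\sigma=\rho^D$.
\begin{enumerate}
\item An orthonormal family $e_1,\dots,e_j$ and points $I_*,I_1,\dots,I_N\in B_1$
with $I_i\in I_*+i\rho e_1+\operatorname{span}(e_2,\dots,e_j)$ and
$\Delta(I_i)\ge\rho$, such that $|e_l\cdot\om(I_i)|\le\sigma$ for all $i,l$.
\item A set $S\subset\{2,\dots,s\}$, an index $j_0\in S$, and numbers
$y_{ji}\in[-1,1]$ $(j\in S,\ 1\le i\le N)$, with $y_{j_0i}\in\rho\Z$ and with
$0,Y_{j1},\dots,Y_{jN}$ mutually $\rho/2$-separated for each $j\in S$, such that
the matrix $b_{il}=\sum_{j\in S}\mathcal B_j(y_{ji},y_{jl})$ satisfies
$|b_{il}-b_{li}|\le\sigma$ for all $i,l$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that, for any $\sigma\le\rho$, each event has probability
$\lesssim\rho^{-C}\sigma$ with $C=C(n)$. The Borel--Cantelli lemma then applies
for $D\ge C+1$. We use the following fact. If a linear map from the space of
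coefficients onto $\R^d$ has a right inverse of norm $L$, the image of the
uniform measure has density $\lesssim L^d$.

(1) Condition on the $P_j$ and $Q_j$. The configurations satisfying all
requirements but the last have a $\sigma$-net with
$O(\sigma^{-n-n^2-(j-1)N})$ elements. Fix one of them. Let $L_i$ be the Lagrange
polynomials in the variable $e_1\cdot I$ for the points $I_i$. Given
$a_i\in\R^n$, the polynomial
\[
Q=\sum_iL_i^2\ a_i\cdot(I-I_i)/\Delta(I_i)
\]
has degree less than $2N$ and satisfies $\nabla(\Delta Q)(I_i)=a_i$. So the $jN$
numbers $e_l\cdot\om(I_i)$ have joint density $\lesssim\rho^{-C}$. They are all
$O(\sigma)$ with probability $\lesssim\rho^{-C}\sigma^{jN}$. Summing over the net
gives $\rho^{-C}\sigma^{N-n-n^2}=\rho^{-C}\sigma$.

(2) Fix $S$ and $j_0$, and let $m=\#S$. The configurations have a $\sigma$-net
with $O(\rho^{-N}\sigma^{-(m-1)N})$ elements. Fix one of them. Choose a subspace
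$\mathcal E\subset\R^N$ of dimension $N'=N-s$, orthogonal to $(1,\dots,1)$ and to
the vectors $(y_{ji})_i$, $j\in S$. Let $G_j$ and $\Phi_j$ be the projections on
$\mathcal E$ of $(g_j(y_{ji}))_i$ and $(\varphi_j(y_{ji}))_i$. These $2m$ random
vectors are independent and bounded. By Lagrange interpolation they have
densities $\lesssim\rho^{-C}$, because $|y_{ji}|\ge|y_{ji}|^\beta\ge\rho/2$ and
$|y_{ji}-y_{jl}|\gtrsim\rho$ for $i\ne l$.

The restriction of the bilinear form $b$ to $\mathcal E$ is
$\sum_jG_j\otimes\Phi_j$. If $b$ is symmetric up to $O(\sigma)$, then
$|\sum_jG_j\wedge\Phi_j|\lesssim\sigma$. Taking the $m$-th exterior power gives
\[
\mathrm{vol}:=\Big|\bigwedge_{j\in S}G_j\wedge\Phi_j\Big|\lesssim\sigma^m .
\]
This volume is the product of the distances from each vector to the span of the
preceding ones, and these spans have codimension greater than $N'-2m$.
Integrating over one vector at a time, $\mathrm{vol}^{-(N'-2m)}$ has expectation
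$\lesssim\rho^{-C}$. By Markov's inequality, $\mathrm{vol}\lesssim\sigma^m$ has
probability $\lesssim\rho^{-C}\sigma^{m(N'-2m)}$. Summing over the net gives
$\rho^{-C-N}\sigma^{N-m(s+2m)}$, and $N-m(s+2m)\ge N-3s^2\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gen}]
Fix $h$ satisfying Lemma \ref{BC}. By Ramsey's theorem there is $N_1=N_1(n)$ such
that any coloring of the pairs of an $N_1$-element set with $2^s$ colors has a
monochromatic subset with $N+s$ elements. Put
\[
D_1=(D+1)^{sN_1^2+1},\qquad\gamma_n=4DD_1,\qquad\gamma=\gamma_n\beta .
\]
Suppose that the steepness inequality, with index $\gamma$ and coefficient $1$,
fails for arbitrarily small $\xi$. For such $\xi$, some set
\[
\{I\in I_0+\Gamma:\ |I-I_0|\le\xi,\ |\pi_\Gamma\om(I)|\le\xi^\gamma\}
\]
meets all spheres about $I_0$ of radius at most $\xi$. By Lemma \ref{omin} it
contains a path-connected set $\mathcal C$ of diameter $\gtrsim\xi$ on which $h$
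varies by $O(\xi^\gamma)$.

\emph{The set $\mathcal C$ is close to $\Sigma$.} Let
$I_*\in\mathcal C\setminus\Sigma$ and $a=\min(\Delta(I_*),\xi)$. Follow a path in
$\mathcal C$ from $I_*$ until it reaches distance $ca$, with $c$ so small that
$\Delta\ge a/2$ on the way. Take an orthonormal basis of $\Gamma$ with $e_1$
pointing from $I_*$ to the endpoint, and a dyadic $\rho\asymp a$ with
$N\rho\le ca$. The path contains points $I_i$ placed as in Lemma \ref{BC}(1), so
$\rho^D<\xi^\gamma$. Hence $\Delta\lesssim\xi^{\gamma/D}$ on $\mathcal C$.

Put $\kappa=\xi^{\gamma/(2D)}=\xi^{2\beta D_1}$. Projecting $\mathcal C$ on the
graph $\Sigma$ moves points by $O(\kappa)$. We obtain a connected set
$\mathcal C'\subset\Sigma$ of diameter $\gtrsim\xi$. On it, \eqref{bil} is
$O(\kappa)$, and $Y_1=h|_\Sigma$ varies by $O(\kappa)$. In particular $y_1$
varies by $o(\xi)$.

\emph{No such set exists in $\Sigma$.} If every $y_j$ varied by less than a small
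multiple of $\xi$, then $x$ would vary by $\gtrsim\xi$, and \eqref{bil} would
take a value $\gtrsim\xi^2$. This settles the case $s=1$. Otherwise it shows that
some $y_{j_0}$, $j_0\ge2$, varies by $\gtrsim\xi$. By \eqref{Y}, there are a
dyadic $\rho_0\asymp\xi^{\beta+1}$ and $N_1$ points of $\mathcal C'$ with
$y_{j_0}\in\rho_0\Z$ whose values $Y_{j_0}$ are $\rho_0$-separated.

These points determine fewer than $sN_1^2$ distances $|Y_j-Y_j'|$. So for some
$\rho=\rho_0^{(D+1)^i}$ with $0\le i\le sN_1^2$, none of the distances lies in
$[\rho^{D+1},\rho)$. Note that $\kappa\le\rho_0^{D_1}\le\rho^{D+1}$. Color each
pair of points by the set of $j$ for which $|Y_j-Y_j'|\ge\rho$. Take $N+s$ points
all of whose pairs have the same color $S$. Then $j_0\in S$ and $1\notin S$. For
each $j\in S$ at most one of these points has $|Y_j|<\rho/2$. Discard such points
and keep $N$ of the others.

On these $N$ points, the terms of \eqref{bil} with $j\notin S$ are
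$O(\rho^{D+1})$ by \eqref{Y}. The first term of \eqref{bil} is symmetric in
$(I,I')$. So $b$ is symmetric up to $O(\rho^{D+1})$, which contradicts Lemma
\ref{BC}(2) for small $\xi$.
\end{proof}

From now on such an $h$ is fixed.

\subsection{A resonant path}
Let $K$ be a large integer; $o(1)$ refers to $K\to\infty$. Put
\[
r_j=K^{-(\beta-2)^{s-j}}\ \ (0\le j\le s),\qquad r=r_1,\qquad
\eta=r_0=r^{\beta-2},\qquad\tau=\eta^4,\qquad\varpi=\nabla h_1 .
\]
Denote the basis vectors by $e_x,e_v,\dots$, and set $\bar e_2=0$ and
$\bar e_j=e_{z_{j-1}}$ for $3\le j\le s$. The vectors
\[
k_i^+=Ke_{y_s}+ie_v,\qquad k_i^-=K(e_x-e_{y_s})+ie_v\qquad(0\le i\le K)
\]
direct the rulings $x=i/K$ and $x+y_s=i/K$ of the quadric $v=x(x+y_s)$.

We define at most $n$ \emph{families} of vectors $k\in\Z^{n-2}$, each vector
carrying a cutoff $\chi_k(X)$. Each of
\[
\bar e_j\ \ (3\le j\le s),\qquad\bar e_j+e_{u_j}\ \ (2\le j\le s),\qquad
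\bar e_j+e_{y_j}\ \ (2\le j<s)
\]
is a family by itself, with $\chi_k=1$. The vectors $\bar e_s+k_i^+$ form one
family, with cutoffs $\chi(Kx-i)$. The vectors $\bar e_s+k_i^-$ form another,
with cutoffs $\chi(K(x+y_s)-i)$. Here $\chi:\R\to[0,1]$ is smooth, equal to $1$
on $[-\frac14,\frac14]$ and supported in $[-\frac13,\frac13]$. Within a family,
the cutoffs have disjoint supports. For $s=1$ the families are $\{e_x\}$ and
$\{e_v\}$, with $\chi_k=1$.

A segment is \emph{allowed} if it is parallel to one of these vectors $k$, if
$|k\cdot\varpi|\le Kr$ on it, and if $\chi_k=1$ within distance $1/(8K)$ of it.

\begin{lemma}\label{path}
There is a polygonal line made of $O(\tau^{-s})$ allowed segments which starts at
$0$, stays within $O(\tau)$ of $\Sigma_1\cap B_{R/2}$, and ends at a point with
$x\ge R/4$.
\end{lemma}

\begin{proof}
For $s=1$ we have $Kr=1$, and a staircase with steps $O(\tau)$ along $v=x^2$ will
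do. Let $s\ge2$. On the quadric, consider the zigzag of rulings whose vertices in
the coordinates $(x,y_s)$ are
\[
(0,0),\ (0,\tfrac1K),\ (\tfrac1K,0),\ (\tfrac1K,\tfrac1K),\ (\tfrac2K,0),\ \dots
\]
For $2\le j<s$, a \emph{$j$-move} takes $y_j$ from any value in $[-r_j,r_j]$ to
any other. An \emph{$s$-move} takes $(x,y_s,v)$ from one vertex of the zigzag to
the next. In both cases $u_j-\varphi_j(y_j)$ and the remaining coordinates have
the same values at the end as at the start.

We claim that a $j$-move which starts within $O(\tau)$ of $\Sigma_1$, with
$y_i=0$ for $2\le i<j$, can be made with $O(\tau^{1-j})$ allowed segments lying
within $O(\tau)$ of $\Sigma_1$. The lemma then follows by concatenating $O(K)$
$s$-moves.

Cut the move into $O(1/\tau)$ steps which preserve $u_j-\varphi_j(y_j)$. Each
step has the form $\la k+\la'e_{u_j}$ with $|\la k|,|\la'|\lesssim\tau$. Here
$k=e_{y_j}$ if $j<s$, and $k=k_i^\pm$ directs the current ruling if $j=s$. In the
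latter case $k$ annihilates the gradient of $v-x(x+y_s)$ on the ruling. Since
$g_j(y_j)=O(r_j^\beta)$ and $|k|\lesssim1/r_j$, during the step we have
\[
|k\cdot\varpi|+|e_{u_j}\cdot\varpi|\lesssim r_j^{\beta-1}+K\tau=o(r_{j-1}).
\]
For $j=2$, the two segments $\la k$ and $\la'e_{u_2}$ are therefore allowed. For
$j\ge3$, write the step as
\[
\la(\bar e_j+k)+\la'(\bar e_j+e_{u_j})-(\la+\la')\bar e_j .
\]
These three segments have directions $\bar e_j+k'$ with $k'\in\{k,e_{u_j},0\}$.
We have $\bar e_j\cdot\varpi=y_{j-1}$, while $k'\cdot\varpi$ does not depend on
$(y_{j-1},u_{j-1})$. Before each segment, use a $(j-1)$-move to set
$y_{j-1}=-k'\cdot\varpi$. Then $(\bar e_j+k')\cdot\varpi=O(K\tau)$ on the
segment, which is thus allowed. A fourth $(j-1)$-move restores $y_{j-1}=0$. The
claim follows by induction on $j$.
\end{proof}

\subsection{The perturbation}
We make an orbit follow this line by a quantitative variant of Arnold's mechanism
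\cite{A}. A pendulum moves close to its separatrix, and its long waiting times
are used to select the phases of the successive kicks.

Write $p=y_1$ and $J=(z_1,X)$, with conjugate angles $q$ and
$\psi=(\psi_1,\dots)$. Attach to the families $\mathcal K_i$ equally spaced
points $q_i\in\T$, and call $\{|q-q_i|\le1/(10n)\}$ the $i$-th \emph{gate}. Fix a
smooth $b:\T\to[0,2]$ which equals $1+q-q_i$ on the $i$-th gate and vanishes on
an interval between any two consecutive gates. Fix a smooth $\chi_0$ supported in
$\{|q|<1/(10n)\}$ with $\chi_0(0)=1$. With $\hat k=(K^2,k)$, put
\begin{align*}
F&=\sum_i\chi_0(q-q_i)\Big[\cos\psi_1+K^{-4}\sum_{k\in\mathcal K_i}
\chi_k(X)\cos(\hat k\cdot\psi)\Big],\\
f&=\frac\eta2\big((p+r)^2-r^2b(q)^2\big)+\mu F,\qquad\mu=\eta^{C_*}K^{-2\ell}.
\end{align*}
The exponent $C_*=C_*(n)$ will be taken large. As
$|F|_{C^\ell}\lesssim K^{2\ell}$, we have $|f|_{C^\ell}\lesssim\eta$. We write
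$A=\tO(B)$ if $|A|\le\eta^{-C}B$ for large $K$, where $C$ depends on $n$ but not
on $C_*$.

\smallskip
$\bullet$ {\bf The motion for $\mu=0$.} Let $J$ be within $\eta^3$ of
$\{0\}\times(\Sigma_1\cap B_{R/2})$, and put $\tilde h=h+\frac\eta2(p+r)^2$.
Uniformly for $|\bar p|\le3$, and with any fixed number of $\bar p$-derivatives,
\begin{equation}\label{scale}
\begin{aligned}
\tilde h(r\bar p,J)&=\eta r^2\big(\tfrac12(\bar p+1)^2+o(1)\big),\\
\partial_J\tilde h(r\bar p,J)&=(r\bar p,\varpi(X))+O(\eta^3).
\end{aligned}
\end{equation}
So in this range $\tilde h_{pp}\asymp\eta$, and $\tilde h(\cdot,J)$ has a unique
minimum, at $p_*(J)=-r(1+o(1))$. The minimal value is a constant $H_*$ on
$\{0\}\times\Sigma_1$. Put
\[
\mathsf e(J)=H_*-\tilde h(p_*(J),J),\qquad
\om_*(J)=-\nabla\mathsf e=\big(-r(1+o(1)),\ \varpi(X)+O(\eta^3)\big).
\]
Note that $D\om_*=\tO(1)$. We work on the branch $p>p_*$ of the level $H=H_*$,
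at points where $\mathsf e\asymp\mu^{5/6}$. If the term $\mu F$ is dropped, $J$
is constant and
\[
\nu:=\dot q=\tilde h_p\asymp\eta(p-p_*)\asymp
\big(\eta\,\mathsf e+\eta^2r^2b(q)^2\big)^{1/2}.
\]
The map from the entrance of one gate to the entrance of the next is then
\[
\mathcal S(J,\psi)=(J,\psi+\Omega(J)),\qquad\Omega=\int\tilde h_J\,\nu^{-1}dq.
\]
Differentiate, using $\partial_Jp=-\tilde h_J/\nu$ and
$|\tilde h_J-\om_*|\lesssim\nu/\eta$. The derivative of the integrand is
$\tilde h_{pp}\nu^{-3}\om_*\otimes\om_*+O(\nu^{-2})$. Since $b$ vanishes on an
interval,
\begin{equation}\label{twist}
D\Omega=\kappa\,\om_*\otimes\om_*+\tO(\mu^{-5/6}),\qquad
\kappa:=\int\frac{\tilde h_{pp}}{\nu^3}\,dq\asymp\eta^{-1/2}\mu^{-5/4}.
\end{equation}

\smallskip
$\bullet$ {\bf The passage through a gate.} The true map is
$\mathcal S\circ\mathcal G$, where $\mathcal G$ is the passage through the gate
followed by the inverse of the unperturbed passage. In the gate
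$\nu\asymp\eta r$, and we use $q$ as time. The unperturbed flow is a shear whose
derivatives of order at most four are $\tO(1)$. After conjugation by this shear,
the vector field is $\tO(\mu)$ in $C^2$. Hence, in $C^1$,
\begin{equation}\label{G}
\mathcal G(J,\psi)=\big(J-\mu\,\partial_\psi\mathcal M(J,\psi)+\tO(\mu^2),\
\psi+\tO(\mu)\big),
\end{equation}
where $\mathcal M=\int F\,\nu^{-1}dq$ is computed along the unperturbed passage
and is $\tO(1)$ in $C^3$. For given $J$, at most one vector $k$ of the family has
$\chi_k\ne0$, and
\[
\mathcal M=A_0\cos(\psi_1+\phi_0)+K^{-4}\chi_kA_k\cos(\hat k\cdot\psi+\phi_k).
\]
Here $A_k=|\int\chi_0(q-q_i)\,e^{\mathrm i\hat k\cdot\psi(q)}\nu^{-1}dq|$, and
$A_0$ is defined likewise with $\psi_1(q)$. Put
$\delta_k=k\cdot\varpi(X)/(K^2r)$. By \eqref{scale}, with any fixed number of
$q$-derivatives,
\[
\frac{d\psi_1}{dq}=\frac1\eta\,\frac{q-q_i+o(1)}{1+q-q_i+o(1)},\qquad
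\frac{d(\hat k\cdot\psi)}{dq}=\frac{K^2}\eta\,
\frac{q-q_i+\delta_k+o(1)}{1+q-q_i+o(1)}.
\]
Stationary phase, van der Corput's lemma and integration by parts
\cite[Ch.~VIII]{S} give $A_0\asymp\eta^{-1/2}r^{-1}$ and
\begin{equation}\label{amp}
\begin{cases}
A_k\asymp A_0/K&\text{if }\delta_k=o(1),\\
A_k\lesssim A_0/K&\text{if }|\delta_k|\le1/2,\\
A_k=O(\eta^L)\ \text{for each fixed }L&\text{if }|\delta_k|>1/2.
\end{cases}
\end{equation}

\subsection{Proof of Theorem \ref{instab}}
A \emph{good curve} is a $C^1$ curve $\vs\mapsto(J(\vs),\psi(\vs))$,
$|\vs|\le10/r$, in the entrance section of a gate, such that
\[
|J'|\le\mu^{9/8},\qquad|\psi'-\om_*(J)|\le\mu^{1/8}.
\]
Its \emph{center} is $J(0)$.

\begin{lemma}\label{step}
Consider a good curve at the $i$-th gate. Assume that its center $(z_1,X)$ is
within $\eta^3/2$ of $\{0\}\times(\Sigma_1\cap B_{R/2})$ and satisfies
$\frac12\le\mu^{-5/6}\mathsf e\le2$. Then its image contains a good curve at the
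next gate such that, from the old center to the new one:
\begin{enumerate}
\item $J$ and $\mathsf e$ change by $\tO(\mu)$, and the sign of the change of
$\mathsf e$ can be prescribed;
\item $X$ changes by $Z+\tO(\mu^{9/8})+O(\mu\eta^L)$, for each fixed $L$.
\end{enumerate}
One may always take $Z=0$. If $X$ is within $\tau$ of an allowed segment with
direction $k\in\mathcal K_i$, one may take $Z=\la k$ for any
$|\la|\le\mu K^{-5}$.
\end{lemma}

\begin{proof}
Let $(J^+(\vs),\psi^+(\vs))$ be the image. Evaluate
$\om_*,A_0,A_k,\chi_k,\delta_k$ at the center. We have
$\psi(\vs)=\psi(0)+\vs\om_*+\tO(\mu^{1/8})$ in $C^1$. So by \eqref{G}, in $C^1$,
\begin{gather*}
J^+(\vs)=J(0)+\mu\mathcal V(\vs)+\tO(\mu^{9/8}),\\
\mathcal V=A_0\sin\vartheta_0\ e_{z_1}+K^{-4}\chi_kA_k\sin\vartheta_k\ \hat k .
\end{gather*}
The phases $\vartheta_0$ and $\vartheta_k$ are affine in $\vs$, with slopes
$-r(1+o(1))$ and $\hat k\cdot\om_*=-K^2r(1-\delta_k+o(1))$. By \eqref{amp},
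\begin{equation}\label{dom}
\om_*\cdot\mathcal V=-A_0r(\sin\vartheta_0+o(1)),\qquad
\om_*\cdot\mathcal V'=A_0r^2(\cos\vartheta_0+o(1)).
\end{equation}

For either sign, there is an interval in $\{|\vs|\le5/r\}$ on which $\vartheta_0$
runs through $\pm[\pi/6,\pi/3]$ modulo $2\pi$. We choose $\vs_*$ in this
interval. If $|\delta_k|\le1/2$, then $\vartheta_k$ makes a full turn there, so
$\sin\vartheta_k(\vs_*)$ can be given any value in $[-1,1]$. If
$|\delta_k|>1/2$, the second term of $\mathcal V$ is $O(\eta^L)$ for any choice.
Within $\tau$ of an allowed segment with direction $k$ we have $\chi_k=1$ and
$\delta_k=O(1/K)$, so $K^{-4}A_k\ge K^{-5}$. Thus $J^+(\vs_*)$ satisfies (2). It
satisfies (1) by \eqref{dom}, since $\nabla\mathsf e=-\om_*$.

For $|\vs-\vs_*|\le\mu^{1/8}$, \eqref{dom} and $A_0r^2\gtrsim1$ give
$\om_*(J^+)\cdot(J^+)'\gtrsim\mu$, while $(J^+)'=\tO(\mu)$. By \eqref{twist},
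\[
(\psi^+)'=\Theta\,\om_*(J^+)+\tO(1),\qquad
\Theta:=\kappa\,\om_*(J^+)\cdot(J^+)'\gtrsim\mu^{-1/4}.
\]
Take $\int_{\vs_*}^{\vs}\Theta$ as the new parameter. Its range extends to a
distance $\gtrsim\mu^{-1/8}$ on both sides of $0$. In this parameter,
$(J^+)'=\tO(\mu^{5/4})$ and $(\psi^+)'-\om_*(J^+)=\tO(\mu^{1/4})$. For large
$C_*$ we obtain a good curve with center $J^+(\vs_*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{instab}]
Start from the good curve $J\equiv(z_1,0)$, $\psi=\vs\om_*$, where $z_1$ is
chosen so that $\mathsf e=\mu^{5/6}$. Apply Lemma \ref{step} repeatedly, always
moving $\mathsf e$ towards $\mu^{5/6}$. Choose the vectors $Z$ so that their
partial sums run along the line of Lemma \ref{path}. That is, take $Z=0$ unless
the gate carries the direction $k$ of the current segment. In that case advance
by $\mu K^{-5}|k|$, or to the end of the segment if this is nearer.

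The whole line takes $O(\tau^{-s}K^5/\mu)=\tO(1/\mu)$ passages. We check
inductively that the lemma remains applicable. The accumulated error in $X$ is
$\tO(\mu^{1/8}+\eta^L)$, which is less than $\tau$ if $C_*$ and $L$ are large in
terms of $n$. So $X$ stays within $\tau$ of the line, and within $O(\tau)$ of
$\Sigma_1\cap B_{R/2}$. The ratio $\mu^{-5/6}\mathsf e$ stays in $[\frac12,2]$.
Finally $\mathsf e(0,X)=O(\tau)$ and $\partial_{z_1}\mathsf e\asymp r$, so
$z_1=O(\tau/r)=o(\eta^3)$.

Each good curve lies in the image of the preceding one. Hence a single orbit
meets them all, and along it $x$ increases by at least $R/5$. Each passage lasts
$O((\eta\,\mathsf e)^{-1/2})$, so for large $C_*$ the total time satisfies
\[
T\le\mu^{-2}=\eta^{-2C_*-4\ell/(\beta-2)^s}.
\]

Given $\al\ge6\gamma_n$, let $\beta$ be the largest even integer with
$\gamma_n\beta\le\al$. Then $\beta-2\ge\al/(2\gamma_n)$. By Proposition
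\ref{gen}, $h$ is steep with all indices equal to $\al$, since indices may be
increased. Recall that $|f|_{C^\ell}\le C\eta$. Given a small $\eps$, take the
least $K$ with $C\eta\le\eps$. Then $\eta\asymp\eps$, and the theorem follows.
\end{proof}

\appendix
\section{Smoothing estimates and normal form}

\begin{lemma}[{\cite[Section 4.2 and Theorem 4.1]{BMM}}]\label{smooth}
Let $\ell\ge n+1$, $|f|_{C^\ell(B_R\times\T^n)}\le\eps$ and $K'\ge1$. There is a
real-analytic function
$\mathtt f=\sum_{|k|_1\le K'}\mathtt f_k(I)e^{\mathrm ik\cdot\theta}$, with
entire coefficients, such that
$|\mathtt f_k(I)|\lesssim\eps(1+|k|)^{-n-1}$ for $|\operatorname{Im}I|\le1/K'$,
and
\[
|f-\mathtt f|_{C^1(B_{R/2}\times\T^n)}\lesssim(K')^{1-\ell}\eps .
\]
\end{lemma}

Let $D_\varrho$ and $\T^n_\sigma$ be the complex neighborhoods of $D$ and $\T^n$
of widths $\varrho$ and $\sigma$, and put
$\|\mathtt f\|_{\varrho,\sigma}=\sup_{D_\varrho}\sum_k|\mathtt f_k|e^{\sigma|k|_1}$.

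\begin{lemma}[P\"oschel \cite{P}; see also {\cite[Appendix B]{BMM}}]\label{nf}
There is $c=c(h)>0$ with the following property. Let $D\subset B_{R/2}$, and let
$\Lambda\subset\Z^n$ be a sublattice such that $|k\cdot\om|\ge\gamma$ on $D$ for
all $k\notin\Lambda$ with $|k|_1\le K$. Let $\mathtt f$ be real-analytic, with
\[
\|\mathtt f\|_{\varrho,\sigma}\le\epsilon\le c\gamma\varrho/K,\qquad
\varrho\le c\min(1,\gamma/K),\qquad K\sigma\ge6 .
\]
Then there is a real-analytic symplectic map
$\Psi:D_{\varrho/2}\times\T^n_{\sigma/6}\to D_\varrho\times\T^n_\sigma$ with
$(h+\mathtt f)\circ\Psi=h+g+f^*$. All harmonics of $g$ lie in $\Lambda$, and
$\|f^*\|_{\varrho/2,\sigma/6}\le e^{-K\sigma/6}\epsilon$. The map $\Psi$ displaces
$I/\varrho$ and $\theta/\sigma$ by $O(K\epsilon/(\gamma\varrho))$.
\end{lemma}

\section{Uniform finiteness}

\begin{lemma}\label{omin}
Let $h$ be analytic near a compact cube $\overline B$. Let $(S_a)_{a\in\R^d}$ be a
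family of subsets of $\overline B$ defined by finitely many polynomial equations
and inequalities in $(a,I,h(I),\om(I))$. There is $C$, independent of $a$, such
that $S_a$ is a union of at most $C$ pieces with the following property. Any two
points of a piece are joined inside it by a path of length at most $C$, which
splits into at most $C$ intervals in whose interiors the path is $C^1$ and $h$ is
monotone.
\end{lemma}

\begin{proof}
The family is definable in the o-minimal structure $\R_{\rm an}$ \cite{DM}. By
cell decomposition \cite[Ch.~3]{D}, each $S_a$ is a union of boundedly many
cells. Each cell is the image of a point or an open cube under a homeomorphism
which is definable uniformly in $a$. The images of straight segments form a
definable family of paths. By the monotonicity theorem with parameters
\cite{D,DM}, each such path splits into boundedly many intervals in whose
interiors it is $C^1$ and on which $h$ and all coordinates are monotone. This
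also bounds its length.
\end{proof}

Subanalytic geometry was applied to steepness by Niederman \cite{Ni06}, in order
to characterize steep functions.

\end{document}
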